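\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{defin}{\par\medskip\noindent\textbf{Definition.}}{\par\medskip}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title{\large\bfseries POLYNOMIAL BOUNDS FOR TRIANGULATIONS OF\\ HAKEN 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a Haken 3-manifold other than a closed Seifert fibred space. We show that two triangulations of $M$, with $p\le q$ tetrahedra, are related by at most $q^C+2^{Cp}$ Pachner moves, where $C$ is an absolute constant. The boundary may have any genus and the JSJ-decomposition may contain fibred pieces. More precisely, the number of moves is bounded by one polynomial, independent of $M$, in $p+q$ and the total genus of a short hierarchy. The earlier bound was a tower of exponentials of exponential height.
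\end{abstract}

\section{INTRODUCTION}

Pachner~\cite{Pa} proved that two triangulations of a PL manifold are always joined by finitely many local modifications. In dimension three they are the following.

\begin{defin}
A \emph{Pachner move} replaces some distinct tetrahedra, arranged as a proper part of the boundary of a 4-simplex, by the complementary part of that boundary. We also allow a tetrahedron to be attached or removed so as to perform a two-dimensional move on the boundary of the manifold.
\end{defin}

Triangulations need not be combinatorial. Our 3-manifolds are compact and orientable. A \emph{Haken} manifold is irreducible, has incompressible (possibly empty) boundary, and contains a two-sided incompressible surface other than a disc or a sphere.

Mijatovi\'c~\cite{M3} bounded the number of moves between triangulations of a Haken manifold that has no surface bundle or semi-bundle among its strongly simple JSJ pieces. For triangulations with $p$ and $q$ tetrahedra, his bound is a sum of two towers of exponentials, of heights $2^{200p}$ and $2^{200q}$. He weakened the hypothesis in~\cite{M4}, with a bound of the same shape, and Coward and Lackenby~\cite{CL} used this work to bound Reidemeister moves. We know of no better published bound for general Haken manifolds. We prove the following.

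\begin{thm}\label{thm:intro}
There is a constant $C$ with this property. Let $M$ be a Haken 3-manifold which is not a closed Seifert fibred space and which has a triangulation with $t$ tetrahedra. Let $P$ and $Q$ be any triangulations of $M$, with $p$ and $q$ tetrahedra. Then at most
\[
(p+q)^C+2^{Ct}
\]
Pachner moves transform $P$ into a triangulation isomorphic to $Q$. The isomorphism preserves each component of $\partial M$ and is isotopic to a homeomorphism supported in the characteristic submanifold.
\end{thm}

Taking $t=\min(p,q)$ replaces the towers by a single exponential with linear exponent. For a fixed manifold the bound is a polynomial, and only its constant term depends on the manifold. Closed Seifert fibred spaces are treated separately in~\cite{M2}, and we leave them aside.

The closest recent result is Lackenby's polynomial bound on Reidemeister moves for each link type~\cite{La2}. There the degree depends on the length of a hierarchy for the link exterior. Kuperberg~\cite{Ku} solved the homeomorphism problem in elementary time, by a method that does not bound Pachner moves.

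One would like to remove the term $2^{Ct}$ altogether. We do not achieve this. Theorem~\ref{thm:main} shows that the term comes only from the genus of the surfaces in a hierarchy. For example, for hyperbolic surface bundles with fibre $S$ the number of moves is bounded by one polynomial in $p+q+|\chi(S)|$.

The proof has two parts. First, a normal surface of small genus and exponential weight can be made a subcomplex by polynomially many moves. This lets us place the same short hierarchy in both triangulations. Second, the two cell structures induced on its surfaces are compared. They nearly agree wherever they face a rigid piece, and this information spreads through the $I$-bundles with only additive losses.

Several ideas are borrowed. The hierarchy follows Haken, Matveev~\cite{Ma} and Mijatovi\'c~\cite{M3}. The procedure in Lemma~\ref{lem:merge} is of the kind used by Agol, Hass and Thurston~\cite{AHT} and by Erickson and Nayyeri~\cite{EN}; see also~\cite{LY}. Our spanning forest is a discrete analogue of Gaboriau's independent generators~\cite{Ga}. Finding a torus when a normal surface cannot be simplified quickly is a strategy of Lackenby~\cite{La1,La2}. Lemma~\ref{lem:pa} is a version of the conjugator bound of Masur and Minsky~\cite{MM} that is uniform in the surface.

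Section~\ref{sec:normal} deals with normal surfaces and with the 3-ball. Sections~\ref{sec:curves} and~\ref{sec:pieces} compare cell structures on surfaces and on the pieces of a hierarchy. Section~\ref{sec:hier} defines the hierarchy and states the main theorem, which is proved in section~\ref{sec:proof}.

\section{SKELETA AND NORMAL SURFACES}\label{sec:normal}

Fix a parameter $n\ge2$. A quantity is \emph{small} if it is at most $n^c$ for an absolute constant $c$, and \emph{exponential} if its logarithm is small. Our lemmas turn small data into small data, with a larger $c$. They will be nested only a bounded number of times. When a construction is iterated more often, we bound its sizes directly.

\subsection{SKELETA}

A \emph{skeleton} of $M$ is a finite two-dimensional cell complex $K$, with $\partial M\subset K\subset M$, which cuts $M$ into balls, its \emph{3-cells}. Attaching maps need not be injective. Coning the cells in order of dimension gives the \emph{derived triangulation}, whose number of tetrahedra is the \emph{size} of $K$. We identify a triangulation with its 2-skeleton.

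A \emph{bisection} divides an edge by a vertex, a 2-cell by an edge, or a 3-cell by a 2-cell whose boundary is a simple closed curve in the cut-open ball. Two skeleta are \emph{equivalent} if, up to isotopy, they are joined by a small number of bisections and their inverses, through skeleta of small size. The equivalence is \emph{rel} $\Gamma$, for a graph $\Gamma\subset\partial M$, if $\Gamma$ is a subcomplex throughout and the isotopy preserves it. If $\Gamma$ is the whole 1-skeleton of a subsurface of $\partial M$, we say rel that subsurface. An equivalence rel $\partial M$ can be carried out inside any larger manifold. Cell structures on a surface that are related in the analogous way are called \emph{close}.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(a)] Equivalent triangulations are related, up to isotopy, by a small number of Pachner moves.
\item[(b)] A small skeleton is equivalent to its derived triangulation, and to any small subdivision of its 2-complex.
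\item[(c)] Removing a 2-cell $D$ through a free edge $e$ is an equivalence, provided that the result is a skeleton and $D$ is embedded in its cut-open 3-cell.
\end{itemize}
\end{lem}

\begin{proof}
A triangulated disc with embedded simplices is shellable. By following shellings, two cones meeting in a disc can be made into one cone with a linear number of Pachner moves; compare \cite[\S5]{Li}. This accounts for the effect on the derived triangulation of bisecting a 3-cell. It also accounts for stellar subdivisions, and hence for passing from a triangulation to its derived subdivision. Bisecting an edge or a 2-cell retriangulates that cell by a small number of moves of dimension one or two. Each of these extends over its star by a small number of moves. This proves (a).

A 2-cell is subdivided one edge at a time. A 3-cell is coned by cutting off tetrahedra along a shelling of its boundary. This proves (b). For (c), push the arc $\partial D-e$ off $D$ to an arc $\delta$ in the boundary of the 3-cell. Add a 2-cell bounded by $e\cup\delta$, erase $e$, delete the resulting 2-cell, and erase $\delta$.
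\end{proof}

\subsection{CUTS AND MERGES}

Consider $w$ \emph{items} arranged in \emph{stacks}, which are intervals of integers. A \emph{band} is an isometry between two subintervals, its \emph{bases}; it joins each item to its image. Suppose that the bands join the items into disjoint paths.

A \emph{tile} is a subpath. A \emph{block} is a family of consecutive parallel tiles, and its \emph{height} is their number. Initially the blocks are the stacks. A \emph{cut} divides a block into an upper and a lower block. A \emph{merge} joins two blocks of equal height, tile by tile, along a band. A \emph{spiral} of period $r>0$ and height $H$ is a family of parallel subpaths, with disjoint interiors, joining $x$ to $x+r$ for all $x$ in an interval of length $H$.

\begin{lem}\label{lem:merge}
Suppose that $w$ is exponential, that the numbers of stacks, bands and paths are small, and that $H/r$ has a small bound over all spirals. Then a small number of cuts and merges makes each path into a block of height one. They can be ordered so that each acts on blocks of greatest height.
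\end{lem}

\begin{proof}
Place each tile at the position of one of its items. The edges between tiles then fall into bands, each following a fixed sequence of the original bands. Count each free end of a path as an extra base of length one, so that every tile lies in exactly two bases. A \emph{row} is a class of the equivalence relation on tiles generated by lying in a common base. Let $\kappa$ be the number of bases minus twice the number of rows.

Let $g$ be a band with disjoint bases $I$ and $I'$. To \emph{contract} $g$, merge each tile of $I$ into its partner in $I'$. At most one base runs across each extremity of $I$, and we divide its band there. Each such division adds two bases, but leaves a row on that side of $I$. The two bases of $g$ disappear, and so does the row that contained $I$. Hence $\kappa$ does not increase.

If the bases of $g$ overlap, then $g$ is not a reflection, because there are no cycles. So it is a spiral of some period $r$. We contract it from the top, $r$ tiles at a time. This takes a small number of steps, and the same count shows that $\kappa$ does not increase.

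Now repeat the following. While some row has exactly two bases and is not a finished path, contract a band based there. Its other base is in a different row, and the number of bases drops. When no such row remains, the number of bands is at most $3\kappa$. Then contract the widest band. The number of remaining edges falls by a factor of at most $1-1/3\kappa$, so the process stops after a small number of rounds. Each contraction increases the number of blocks by a bounded amount, and takes a number of cuts and merges proportional to the number of blocks. Finally cut the blocks into single tiles.

No operation produces a block taller than those it uses. We may therefore sort the operations by decreasing height, keeping the original order among equal heights.
\end{proof}

\subsection{MAKING A NORMAL SURFACE A SUBCOMPLEX}

Let $T$ be a triangulation of $M$. Let $F$ be a two-sided surface that meets each tetrahedron in normal triangles, quadrilaterals or octagons. Add to $F$ any missing vertex links. Then $M$ is the union of a ball about each vertex and a collar $F\times[-\frac12,\frac12]$ with embedded interior. We choose the collar so that the slab over each normal disc lies in its tetrahedron, and so that slabs over consecutive parallel discs share a horizontal face. The interval direction is called \emph{vertical}.

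Let $\Pi$ be the image of $F\times\{\pm\frac12\}$. Consider a piece of a tetrahedron, cut along $F$, that contains no vertex. In it $\Pi$ is a disc, a tripod times an interval, the cone on the complete graph on four vertices or, next to an octagon, two discs joined by a strip with a free edge.

A \emph{shortening twist} is a Dehn twist along a torus or annulus $A$ that takes $(F,\Pi)$ to another such pair, lowers the number of points of $F$ on each edge that meets $A$, and leaves the other numbers unchanged. We require that $A$ meet some edge. Given a graph $\Gamma\subset\partial M$ that is a subcomplex of $T$, call $F$ \emph{untwisted} if it has no shortening twist disjoint from $\Gamma$. Every surface becomes untwisted after finitely many shortening twists.

\begin{prop}\label{prop:realise}
Suppose that $T$ is small and that $F$ is untwisted and has exponential weight. Suppose that $|F\cap\Gamma|$, the total genus of $F$, and its numbers of components and boundary circles are small. Then $T$ is equivalent rel $\Gamma$ to a skeleton containing $F$. Outside the vertex balls this skeleton is the union of $F$, $\Pi$ and $G\times[-\frac12,\frac12]$, for a graph $G\subset F$.
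\end{prop}

\begin{proof}
\step{Step 1: paths.} Let $T$ have $t$ tetrahedra. The edges of the graph dual to the normal discs fall into $O(t)$ bands of parallel edges. Order them by band, and within each band by position. Let $Y$ be the spanning forest chosen greedily in this order. We claim that membership of $Y$ changes only $O(t)$ times along the bands.

Suppose that $e\notin Y$ but that the next edge $e^+$ of its band is in $Y$. Then $e$ is the largest edge of a cycle. Lift this cycle to the boundary of the collar of $F$, on the side facing $e^+$. Only $O(t)$ lifted edges have no neighbour in their band on their own side. If there were more edges $e$ than this, a non-empty mod 2 sum of the lifted cycles would avoid them all. Push that sum across to the neighbouring edges, and let $e$ be the largest of the chosen edges involved. We obtain a mod 2 cycle containing $e^+$ whose other edges precede $e^+$. This contradicts $e^+\in Y$ and proves the claim.

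Let $Y^*$ be the union of the normal arcs not dual to edges of $Y$. It contains $\partial F$ and has small first Betti number. Subdivide $F$ barycentrically. Each triangle has one edge in $Y$ or $Y^*$, and the opposite vertex in the other graph. The remaining edges join the triangles into cycles, one in each component of $F$.

Declare the following vertices \emph{special}:
\begin{itemize}
\item the vertices of any triangle that is first or last in its stack, or that meets $Y$ differently from a neighbour in its stack;
\item the points of $F\cap\Gamma$;
\item a small number of others, so that each component of $F$ or $\partial F$ contains one and their removal makes $Y^*$ a forest.
\end{itemize}
A triangle is special if one of its vertices is. The number of special cells is small. The star of a non-special vertex, with its part of $Y\cup Y^*$, can be pushed to the next sheet on either side.

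Make each special triangle a stack and a path by itself. The other triangles are then joined into a small number of paths by a small number of bands. Let $\mathcal S$ be this forest of paths, and let $\mathcal Y$ be the forest obtained from $Y\cup Y^*$ by deleting the special vertices.

\step{Step 2: spirals.} We show that $H/r$ has a small bound over the spirals of $\mathcal S$.

In either forest, identify consecutive parallel cells. The forest immerses into the quotient graph, which is small. A loop in the quotient has a \emph{holonomy}, an isometry between two intervals of parallel cells. A \emph{coil} of period $r$ is a cyclically reduced loop, not a proper power, whose holonomy is a translation by $r$ with a domain of length at least $100r$. That length is its \emph{height}. The points of the domain are its \emph{levels}, and the images of the domain along the loop are its \emph{windows}. We identify a coil with its inverse and its cyclic permutations; this affects the height by at most $r$. A tall spiral is a power of a coil. Fix the period $r$.

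\medskip\noindent
$(*)$ \emph{Distinct windows, of one coil or of two, overlap in fewer than $5r$ cells.}
\medskip

Otherwise the commutator of the two based loops lifts to a closed path in a forest. The loops then commute in a free group, so they coincide up to inversion. This is impossible for distinct windows. Every coil has a window that reaches the end of a class of parallel cells, so $(*)$ shows that the number of coils is small.

A coil $z$ of $\mathcal S$ traces a loop in the quotient of $\mathcal Y$ on each of its two sides. If this loop reduces to a coil $\gamma$, then $z$ \emph{abuts} a definite side of $\gamma$. A coil in $\partial F$ has only one side.

\medskip\noindent\textbf{Claim.} The heights of the coils abutting a side of $\gamma$ add up to the height of $\gamma$, with an error of at most a small multiple of $r$.
\medskip

The upper bound follows from $(*)$. For the lower bound, discard $10r$ levels at each end of $\gamma$. The lifts of $\gamma$ at the remaining levels form a union $U$ of $r$ disjoint paths. Delete $U$ and the special vertices from $Y\cup Y^*$, and call the components attached to $U$ \emph{branches}. A branch is \emph{bad} if it is attached to $U$ more than once or is adjacent to a special vertex. A level is bad if a bad branch is attached to the lift at that level, or if the lift contains an end of $U$. Since $\mathcal Y$ is a forest, the number of bad levels is at most $4r$ plus a small number.

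A branch at a good level contains no vertex of a discarded lift, since those lifts continue the ends of $U$. Pushing it by one step therefore gives a subtree disjoint from $U$. This subtree is a good branch unless it contains a special vertex. Each special vertex is met in this way at most twice. So the good levels form a small number of intervals, and over each interval the branches are parallel.

Every circle of $\partial F$ contains a special vertex, so a good branch misses $\partial F$. Thus if $\gamma$ has a good level, it either lies in $\partial F$ or misses it. At each good level, walk along the given side of the lift and around its branches. The triangles passed form a path from a triangle to its translate by $r$. No triangle is passed at two levels, so after discarding a small number of levels none is special. Each remaining interval that is long enough gives a coil of $\mathcal S$ abutting $\gamma$. This proves the claim.

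Choose $H_0$ to be a sufficiently large small multiple of $r$. Then a coil $z$ of $\mathcal S$ of height above $H_0$ abuts coils on both sides. Indeed, suppose that one of its sides reduced to a proper power of a loop $\delta$. By the claim for $\delta$, the coil $z$ would have a long overlap with a coil of smaller period. The two would commute, and $z$ would be a proper power.

Form a graph whose nodes are the coils of $\mathcal Y$ and whose edges are the coils of $\mathcal S$ of height above $H_0$. At a node not in $\partial F$, the total heights on the two sides differ by at most a small multiple of $H_0$. Take both orientations of each edge and both directions of passage through each node. The heights then define a flow, which we decompose into cycles and paths. Suppose that some edge is taller than the total discrepancy. Then there is a closed walk, or a walk between two nodes in $\partial F$, that passes through each node from one side to the other and uses each edge at most twice.

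We construct a shortening twist from this walk. Trim the windows of its nodes by $10r$ and those of its edges by $20r$. Thicken each node slightly. The slabs over the nodes and edges then form solid tori. By $(*)$ and its proof, they meet only along the annuli where an edge abuts a node. Each has coordinates $(u,s,y)$, with $u\in\RR/\ZZ$ running along the coil, $s$ across it and $y$ vertically, in which
\[
F=\{y-ru\in\ZZ\},\qquad \Pi=\{y-ru\in\tfrac12+\ZZ\}.
\]
Choose $u$ on the nodes first and extend it over the edges. The coordinates then match up to translation and the change $(u,y)\mapsto(-u,-y)$. So the union is a circle bundle over a surface, and that surface is a neighbourhood of a train track with vertical ties.

The walk gives an embedded curve or arc carried by this track. We may take it to be two-sided, by doubling it if necessary. As $H_0$ is large, it has an embedded neighbourhood of vertical width $2r$. Let $\psi$ increase linearly from 0 to 1 across this neighbourhood, and apply the twist $u\mapsto u-\psi$. The image of $F$ is $\{y-ru-r\psi\in\ZZ\}$, and the defining function has vertical derivative at least $\frac12$. So the image is again a union of normal discs, and $\Pi$ goes to the corresponding polyhedron. Each vertical segment across the neighbourhood loses $r$ points of $F$. The twist misses $\Gamma$, because the points of $F\cap\Gamma$ are special.

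This contradicts the hypothesis on $F$. So every coil, and hence every spiral, has height at most a small multiple of its period.

\step{Step 3: skeleta.} Apply Lemma~\ref{lem:merge} to $\mathcal S$. Each tile is a strip of triangles. Let $g$ be the total genus of $F$. We first show that every tile shares edges with only a small number of other tiles.

Let $x$ be a tile in a block of greatest height $H$. Choose a vertical direction in which the block has at least $(H-1)/2$ further tiles. An edge shared by $x$ and a neighbour $y$ can be pushed in this direction until one of their two blocks ends. Group the neighbours by their block, by the direction in that block, and by the power of two $\rho$ such that the edge has between $\rho$ and $2\rho$ positions.

Consider a group of $k$ neighbours. Their first $\rho$ positions involve $\rho$ tiles above $x$ and at most $4\rho$ tiles of the other block. Here we use that no block is taller than $H$. These tiles contain at least $k(\rho-1)/2$ distinct adjacent pairs. A simple graph on $F$ with $v$ vertices has at most $3v+6g$ edges, so $k=O(1+g)$. The number of groups is small, and hence so is the number of neighbours of $x$. Every tile is either a single triangle or is formed from two tiles in blocks of greatest height. Later merges do not add neighbours to it. So all tiles have a small number of neighbours.

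At any stage take the union of the boundaries of the strips, and repeatedly remove edges with a free end. Call the resulting graph $G$. Its faces are discs, one for each tile. The pruning is the same for all tiles in a block. A \emph{corner} of a face is a visit of its boundary to a vertex of degree at least three.

Each face $x$ has a small number of corners. To see this, cap off $\partial F$ and let $G'$ consist of the edges bounding $x$ or a neighbouring tile. Every complementary region of $G'$ contains a cap or a tile at distance at most two from $x$, so there are only a small number of regions. The graph $G'$ has no vertices of degree one, and every corner of $x$ has degree at least three in it. Euler's formula now bounds the number of corners.

Each block gives a prism, the product of its face and an interval. Consider the 2-complex made of the walls $G\times[-\frac12,\frac12]$, the horizontal faces of the prisms, and the original cells in the vertex balls. Initially this is a small skeleton, which is obtained from $T$ by adding discs inside the tetrahedra. A cut adds a horizontal disc. A merge deletes a wall between two prisms and then removes walls through free edges.

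It remains to give these complexes small cell structures. Mark the vertices of the initial skeleton, and the corners of each horizontal disc at the time it is added. The number of marked points is small. Keep the boundaries of all horizontal discs as edges. From each marked point, draw vertical edges in the walls as far as the next horizontal disc. A segment over a branch vertex of $G$ ends at marked points, since that vertex was a branch vertex at all earlier stages. So these edges divide the walls into a small number of rectangles, and they include $\Gamma$ outside the vertex balls.

The boundary of a new horizontal disc meets each old vertical edge a small number of times. Lemma~\ref{lem:basic} therefore shows that each cut or merge is an equivalence rel $\Gamma$, with sizes bounded independently of the stage. At the end there are a small number of prisms, all of height one, and we bisect each along $F$.
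\end{proof}

We say that a surface is \emph{realised} when we pass to an equivalent skeleton that contains it.

\subsection{THE 3-BALL}

\begin{prop}\label{prop:ball}
A small skeleton of a 3-ball is equivalent, rel boundary, to a skeleton with a single 3-cell.
\end{prop}

\begin{proof}
Suppose first that the derived triangulation is collapsible. Subdivide so that it is combinatorial. In its second derived subdivision, take the stars of the barycentres in the reverse order of a collapse. Each star meets the union of its predecessors in a disc, as in the proof of the regular neighbourhood theorem~\cite[Ch.~3]{RS}. Each is a cone, so it can be made into one 3-cell. We then merge these cells one at a time.

In general, triangulate the ball and cone off its boundary to obtain $S^3$. Take a maximal family of disjoint non-parallel normal spheres. In each complementary ball containing no vertex, take an almost normal sphere with one octagon. These exist by the work of Rubinstein and Thompson, and their union $F$ can be chosen of exponential weight~\cite[\S2]{M1}.

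Let $R$ be a component of $S^3-F$ containing no vertex, and let $\Pi_R=\Pi\cap R$. Remove a disc from $\Pi_R$ for each boundary sphere of $R$ but one, so as to obtain a spine of a ball. We claim that any such spine collapses to a point. Collapse it as far as possible. The strips next to octagons disappear, since they have free edges. Suppose that a component $\Pi'$ of the two-dimensional part survives. It is contractible, so its regular neighbourhood is a ball, and the boundary of that ball is a normal sphere in $R$. By maximality this sphere is normally parallel to a member of the normal family. So $R$ is a ball with normal boundary and no vertex. We placed an almost normal sphere in every such ball, a contradiction.

Shortening twists preserve the homeomorphism type of $(S^3,F,\Pi)$. So we may untwist $F$ and apply Proposition~\ref{prop:realise}. The moves leave alone the ball about the cone vertex. The complement of that ball is our original ball with a product collar attached, and attaching such a collar is an equivalence.

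Now work outwards from the innermost spheres. Suppose that the inner boundary spheres of $R$ already bound single 3-cells. The union of $R$ with these cells collapses across its outer collar. Each inner ball, with its collar, then collapses through a 2-cell of $\Pi_R$. What remains collapses to a point by the claim. So this union can be made into one 3-cell. The vertex regions and the outermost collar are treated in the same way, since a cone with a collar is collapsible.
\end{proof}

It follows that a small skeleton is equivalent to any small skeleton containing it. In particular we may \emph{insert layers}, that is, product regions along a two-sided subsurface $S$ of a skeleton. Inserting two layers for each bisection, we can replace the cell structure on $S$ by any close one. This is how an equivalence that changes the boundary of a submanifold is carried out inside $M$.

\section{CURVES ON SURFACES}\label{sec:curves}

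Let $S$ be a torus or a compact orientable surface with $\chi(S)<0$. Isotopies may rotate its boundary circles. A curve is \emph{short} for a small cell structure $\mu$ if it crosses each edge at most twice. A small number of short curves fill $S$, unless $S$ is a pair of pants.

For an essential simple closed curve $x$, let $\ell_\mu(x)$ be its least number of intersections with the 1-skeleton. Write $d_y$ for the distance in the annular curve graph of a curve $y$; it measures relative twisting about $y$~\cite{MM}. Put
\[
\|x\|_\mu=\log\ell_\mu(x)+\max d_y(x,a),
\]
where the maximum is over short curves $a$ and curves $y$ crossing both $x$ and $a$. We call $x$ \emph{bounded} if $\|x\|_\mu$ is small.

\begin{lem}\label{lem:curves}
Let $\mu$ and $\nu$ be small cell structures on $S$.
\begin{itemize}
\item[(a)] If they are close, then $\|x\|_\mu$ and $\|x\|_\nu$ differ by a small amount independent of $x$. The same holds for the norms measured in $S$ and in an incompressible subsurface $Z$ that is a subcomplex.
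\item[(b)] Let $x'$ be an essential boundary curve of a neighbourhood in $Z$ of $\partial Z$ and an arc of $x\cap Z$. Then $\|x'\|_\mu-\|x\|_\mu$ has a small upper bound independent of $x$.
\item[(c)] A multicurve with bounded components is a subcomplex of a cell structure close to $\mu$.
\item[(d)] Some homeomorphism makes $\nu$ close to $\mu$. It can be chosen to fix $\partial S$ if the structures agree there. This holds for every compact surface, orientable or not.
\item[(e)] Let $\cK$ be a family of curves with a common small bound on their norms for $\mu$ and $\nu$. Let $S_0$ consist of the non-annular components of the subsurface filled by $\cK$, and of the complementary pairs of pants. Then $\mu$ and $\nu$ are close to structures that agree on $S_0$. If $\cK$ fills $S$, they are close.
\end{itemize}
\end{lem}

We call the curves $x'$ in (b), and $x$ itself if it lies in $Z$, the \emph{surgeries} of $x$ in $Z$.

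\begin{proof}
A bisection multiplies lengths by at most a small factor. Short curves of two consecutive structures intersect a small number of times, so they have small relative twisting. This gives (a). In (b) the estimate on length is clear. A curve $y$ crossing $x'$ either crosses $\partial Z$, which is disjoint from $x'$, or lies in $Z$ and crosses the chosen arc. In both cases the twisting is controlled.

For (c), take a small number of short curves and arcs that cut $S$ into discs. Remove bigons between them. Their union is a cell structure close to $\mu$. Put the multicurve in minimal position with each of them. Its arcs in the faces form a small number of stacks, and breaking each component at one point gives paths.

Consider a spiral of period $r$ and height $H$, about a curve $y$. In the universal cover the multicurve crosses $H/r-O(1)$ consecutive translates of a lift of one of our curves or arcs, once each. These translates are disjoint and nested, so $d_y\ge H/r-O(1)$. Thus Lemma~\ref{lem:merge} applies. Here the blocks are rectangles, a cut adds one edge and a merge deletes one. This proves (c). By breaking the paths at further points, we can also keep a given multicurve as a subcomplex, provided that it belongs to our family and meets the new multicurve a small number of times.

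Part (d) is the usual reduction of a polygon to normal form by cutting and pasting.

For (e), the boundary curves of $S_0$ are bounded: each is assembled from a small number of curves of $\cK$, and any curve crossing it crosses one of those. By (c) and (a) we may pass to a component of $S_0$. Small structures on a pair of pants are close, so suppose that $\cK$ fills $S$. By (d), we may assume that $\nu$ contains a filling pair of multicurves $a,b$ with small intersection number. Their components meet the curves of $\cK$ an exponential number of times, so they have exponential length for $\mu$. Every curve $y$ is crossed by some $x\in\cK$, so the triangle inequality for $d_y$ bounds their twisting. Apply (c) to $a$ and then, keeping $a$, to $b$. Thus both $\mu$ and $\nu$ are close to the cell structure defined by $a\cup b$.
\end{proof}

\begin{lem}\label{lem:pa}
Let $\varphi$ be pseudo-Anosov, or Anosov on the torus. Suppose that $\mu$ and $\nu$ are small and are close to $\varphi(\mu)$ and $\varphi(\nu)$ respectively. Then $\mu$ is close to $\varphi^k(\nu)$ for some $k$.
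\end{lem}

\begin{proof}
The stretch factor $\Lambda$ is exponential, and $1/\log\Lambda$ is small~\cite{Pe}. The reciprocal of the stable translation length of $\varphi$ in the curve graph is also small~\cite{GT}. For the three sporadic surfaces we use the Farey graph, and on the torus we mark a fixed point.

Take a Markov partition with a small number $m$ of rectangles and a primitive transition matrix~\cite{BH}. The widths are the entries of a Perron--Frobenius eigenvector, so their ratios are at most $\Lambda^m$. The same holds for the heights. Normalise the invariant flat metric to have area one, with the largest width equal to the largest height. Then all sides lie between $\varepsilon$ and $1/\varepsilon$, with $1/\varepsilon$ exponential.

We may assume that saddle connections also have length at least $\varepsilon$. Indeed, apply~\cite{GT} to the surface punctured at the singularities. For a small $j$, a saddle connection $\sigma$ and $\varphi^j(\sigma)$ cut it into discs with at most one puncture. The total area is therefore $O(\Lambda^{2j}|\sigma|^2)$.

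Let $\mathbf a$ be a small filling family of short curves of $\mu$, represented by chains of saddle connections. Replace $\mu$ by its image under a power of $\varphi$ so that the horizontal and vertical lengths of $\mathbf a$ are within a factor $\Lambda^2$ of each other. Let $L$ be its total length. The saddle connections of slope at most $2\Lambda^2$ carry at least half of the horizontal length. So, for some exponential $E$, they contain at least $L/E-1$ non-overlapping segments, each inside one rectangle and of horizontal extent at least $1/E$.

For a small $J$, the image of each such segment under $\varphi^J$ is nearly horizontal and crosses every rectangle from side to side. This follows from the Markov property and the fact that the $m^2$-th power of the matrix is positive. In the same way $\varphi^{-J}(\mathbf a)$ contains many nearly vertical segments crossing every rectangle from top to bottom. Transverse crossings of flat geodesics are essential. Hence
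\[
i(\varphi^J\mathbf a,\varphi^{-J}\mathbf a)\ge L/E-1 .
\]
The left side is exponential by hypothesis, and so $L$ is exponential. Normalise a family $\mathbf b$ for $\nu$ in the same way. The lower bound on saddle connections now shows that $i(\mathbf a,\mathbf b)$ is exponential.

By~\cite{He}, there is a path of small length in the curve graph through all the curves of $\mathbf a$ and $\mathbf b$. Given a curve $y$, some $\varphi^j(y)$ with $j$ small crosses every curve of this path. So $d_{\varphi^j(y)}(\mathbf a,\mathbf b)$ is small. Each application of $\varphi$ changes this quantity by a small amount, so $d_y(\mathbf a,\mathbf b)$ is small too. Thus the curves of $\mathbf b$ are bounded for both structures, and Lemma~\ref{lem:curves}(e) applies.
\end{proof}

\section{SIMPLE AND FIBRED PIECES}\label{sec:pieces}

A \emph{pattern} is a graph $\Gamma\subset\partial M$, assumed to be a subcomplex, such that $\partial M-\Gamma$ is incompressible. A set is \emph{clean} if it misses $\Gamma$. A clean incompressible annulus is \emph{essential} unless it is parallel to a boundary annulus that meets $\Gamma$ only in core curves. The pair $(M,\Gamma)$ is \emph{simple} if $M$ is irreducible and atoroidal and has no essential clean annulus. A disc system in a compression body is \emph{complete} if it cuts the body into balls and a collar of $\partial_-$.

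We use the following results, in which $M$ is irreducible and has a small triangulation.

\begin{itemize}
\item[(N1)] Let $(M,\Gamma)$ be simple. Let $F$ be two-sided, incompressible and $\partial$-incompressible with respect to $\Gamma$. Suppose that no component is a sphere, a boundary-parallel disc or torus, or an inessential clean annulus. Suppose that $F$ has at most one boundary curve on each torus that meets $\Gamma$. Then, after an isotopy preserving $\Gamma$ and twists along boundary-parallel tori, $F$ is normal of weight at most an exponential multiple of $|\chi(F)|+|F\cap\Gamma|+|F|$. See \cite[4.1.36, 6.3.20, 6.3.21]{Ma} and, for disconnected $F$, \cite[\S2]{La2}.
\item[(N2)] The JSJ tori, and a maximal system of canonical clean annuli for any pattern, have normal representatives of exponential weight \cite[Propositions 2.4, 2.5]{M3}. If $M$ is atoroidal, these annuli cut it into \emph{chambers} that are simple, Seifert fibred, or $I$-bundles with clean horizontal boundary~\cite[\S6.4]{Ma}.
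\item[(N3)] A compression body has a complete disc system of exponential weight. An atoroidal manifold with incompressible boundary that contains an essential annulus contains one of exponential weight~\cite[\S6]{JT}.
\item[(N4)] A Seifert fibred space with non-empty boundary, other than the solid torus, is cut into solid tori by essential annuli of exponential total weight. They are vertical unless the space is an $I$-bundle over the torus or Klein bottle~\cite[\S5]{Ja}.
\item[(N5)] An $I$-bundle over a surface with boundary is cut into a ball by vertical discs of exponential total weight \cite[Proposition 4.7 and the discussion after it]{M3}.
\end{itemize}

We always untwist these surfaces before applying Proposition~\ref{prop:realise}. Clean twists preserve canonical surfaces up to isotopy. In a simple pair they change neither the isotopy class of $F$ in $M$ nor that of $\partial F$ in $\partial M$, because the tori and annuli involved are inessential. Notice that an atoroidal manifold is simple when $\Gamma$ is the whole 1-skeleton of its boundary. So (N1) lets us realise surfaces rel boundary.

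\begin{lem}\label{lem:transport}
Let $E$ be an $I$-bundle over a surface of negative Euler characteristic, or $T^2\times I$, with a small skeleton. Let $\mu$ be the cell structure on its horizontal boundary and let $\beta$ exchange the ends of the fibres. Then $\beta(\mu)$ is close to $\mu$.
\end{lem}

\begin{proof}
By passing to a double cover we may assume that $E$ is a product. Let $\Gamma$ be the 1-skeleton of the top. Then $(E,\Gamma)$ is simple. For a short curve $x$ of the top, in a position of least length, realise the annulus $x\times I$ by (N1). Its bottom curve is then a subcomplex of a structure close to the given one, so it is bounded. These curves fill, and Lemma~\ref{lem:curves}(e) applies.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $(G,\Gamma)$ be simple, where $G$ is a compression body or an $I$-bundle over a closed surface, and $\chi(G)<0$. Then two small skeleta containing $\Gamma$ induce close cell structures on $\partial G$.
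\end{lem}

\begin{proof}
In this proof ``bounded'' means bounded for both skeleta. The curves that run at most twice along each edge of $\Gamma$ are bounded. A curve crossing none of them is isotopic to a clean curve. If $G$ is an $I$-bundle, their images under $\beta$ are bounded too. Together these curves fill $\partial G$, since otherwise there would be an essential clean annulus. Lemma~\ref{lem:curves}(e) finishes this case.

Otherwise choose a complete disc system $\cD$ that minimises $|\cD\cap\Gamma|$. This number is exponential by (N3). The system is $\partial$-incompressible with respect to $\Gamma$: a clean $\partial$-compression would split a disc in two, and one of the halves could be discarded. So (N1) gives $\cD$ exponential weight in each skeleton. Untwist it with respect to the \emph{empty} pattern. By minimality every shortening twist is clean, so the isotopy class of $\cD$ does not change. Hence we can realise $\cD$ in both skeleta, and $\partial\cD$ is bounded.

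Let $S'$ be $\partial_+G$ cut along $\partial\cD$. Apply Lemma~\ref{lem:curves}(e) to the surgeries in $S'$ of the curves from $\Gamma$. We may then assume that the two structures on $S'$ agree outside collars of $\partial S'$ and a subsurface $R$ that is isotopic to a clean one. Since clean subsurfaces are incompressible, $R$ lies in the top of the product $\partial_-G\times I$ cut off by $\cD$, and is incompressible there.

The two structures on this top agree outside $R$. By Lemma~\ref{lem:transport}, we obtain bounded curves on $\partial_-G$ that cross every curve not isotopic into $R$. A curve that is isotopic into $R$ is not clean in $\partial_-G$, by simplicity. So bounded curves fill $\partial_-G$, and the two structures there are close. By Lemma~\ref{lem:transport} again, the structures on the top are close.

Lemma~\ref{lem:curves} now lets us match them on the interiors of the non-annular components of $R$. So we may assume that $R$ consists of annuli that are pairwise non-isotopic in $\partial_+G$. They are also non-isotopic in the top, since otherwise there would be an essential clean annulus. The relative twisting in each of them can therefore be measured in the top, and it is small. Thus the structures on $S'$ are close. The short curves of $S'$, the curves $\partial\cD$ and the curves from $\Gamma$ fill $\partial_+G$, because every component of $\partial\cD$ crosses one of the last. This completes the proof.
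\end{proof}

\begin{lem}\label{lem:handle}
Two small skeleta of a handlebody that agree on its boundary are equivalent rel boundary.
\end{lem}

\begin{proof}
By (N3) and Proposition~\ref{prop:realise}, the boundary structure is close to one in which some complete disc system has small length. Inserting the same layers in both skeleta reduces us to that case. Take a complete system of least boundary length, and realise it in both, rel boundary, by (N1). By Proposition~\ref{prop:ball}, both skeleta are equivalent to the union of the boundary and these discs.
\end{proof}

\begin{lem}\label{lem:seifert}
Let $W$ be Seifert fibred with non-empty boundary, and let $K_1,K_2$ be small skeleta. If $W$ is a solid torus or $T^2\times I$, assume that the fibre is bounded on one boundary torus.
\begin{itemize}
\item[(a)] The fibre is bounded on every boundary torus.
\item[(b)] Suppose that the skeleta agree on a union $\partial_0W$ of boundary tori and vertical annuli. Then they are equivalent rel $\partial_0W$ after applying a fibre-preserving homeomorphism that fixes $\partial_0W$ and preserves each boundary torus.
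\end{itemize}
\end{lem}

\begin{proof}
Realise vertical annuli cutting $W$ into solid tori, using (N4). For $T^2\times I$ use Lemma~\ref{lem:transport} and (N1) instead. The twisted $I$-bundle over the Klein bottle has two fibrations, and (N4) gives annuli vertical in one of them. The argument below, applied to that fibration, leads to a skeleton of bounded size. So annuli for the other fibration can then be realised too. This proves (a).

For (b), insert the same layers in both skeleta so that the structure on $\partial_0W$ consists of fibres and transverse arcs. Realising the annuli may have changed the boundary. The layers recording this change form copies of $T^2\times I$. We extend one annulus through each copy by (N1) and take parallel copies of it. So we obtain the annuli rel $\partial_0W$.

Each complementary solid torus has a bounded meridian, by (N3). By Lemma~\ref{lem:handle}, its skeleton can be replaced by any other small one with the same boundary. Hence $K_i$ is equivalent to a skeleton specified by the following data:
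\begin{itemize}
\item a small cell structure on the base, with each cone point in a disc of its own;
\item a section over the 1-skeleton, normalised around these discs so that the Seifert invariants $(\alpha,\alpha')$ satisfy $0<\alpha'<\alpha$;
\item an integer $e$ on each other 2-cell, the obstruction to extending the section.
\end{itemize}
The sum of the $|e|$ is small, since $e$ measures the twisting of a meridian about the fibre.

We can move one unit of $e$ across an edge by changing the section there. We can also perform a bisection of the base, or its inverse. Each operation changes at most two solid tori, so it is an equivalence by Lemma~\ref{lem:handle}. The sizes involved depend only on the size of the base and on $\sum|e|$, and so stay small.

By Lemma~\ref{lem:curves}(d), after a homeomorphism we can make the two structures on the base equal. If $\partial_0W\ne\partial W$, move all the obstruction out through the remaining boundary. Otherwise collect it in one 2-cell, where its value is determined by $W$ and the boundary sections. The two sections now differ by a cocycle that vanishes on the fixed part. A homeomorphism rotating the fibres takes one to the other.
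\end{proof}

\begin{lem}\label{lem:body}
Let $G$ be a compression body or an $I$-bundle over a closed surface, with $\chi(G)<0$. Two small skeleta that agree on $\partial G$ are equivalent rel $\partial G$, after twists along boundary-parallel tori.
\end{lem}

\begin{proof}
Realise a complete disc system in both, as in Lemma~\ref{lem:handle}. Proposition~\ref{prop:ball} and Lemma~\ref{lem:seifert} deal with the resulting balls and copies of $T^2\times I$. So we may assume that $G$ is an $I$-bundle.

By (N3), after inserting the same layers in both skeleta, some essential vertical annulus $A$ has boundary of small length. Realise it in both, rel boundary. It cuts $G$ into handlebodies, one of which is an $I$-bundle with $\chi<0$. This one is simple for the pattern given by the 1-skeleton of its horizontal boundary. By Lemma~\ref{lem:rigid}, the two structures on $A$ have small relative twisting. Make them equal and apply Lemma~\ref{lem:handle}.
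\end{proof}

\section{THE HIERARCHY AND THE MAIN THEOREM}\label{sec:hier}

Let $M$ be as in Theorem~\ref{thm:intro}.

\begin{defin}
A \emph{short hierarchy} for $M$ is constructed as follows.
\begin{enumerate}
\item Take two parallel copies of each JSJ torus. If $M$ is closed and atoroidal, take instead two copies of a connected two-sided incompressible surface. A complementary region is \emph{active} if it is neither Seifert fibred nor an $I$-bundle over a closed surface.
\item Let $X$ be an active region. If it contains an essential annulus, let $S_X$ be a maximal system of canonical annuli. Otherwise let $S_X$ be a connected two-sided essential surface with non-empty boundary.
\item In each component of $X$ cut along $S_X$, take the characteristic compression body of the whole boundary. Add its inner boundary to the hierarchy. These closed surfaces bound new regions inside $X$, and we repeat step 2 on the active ones.
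\end{enumerate}
\end{defin}

The closed surfaces of step 3 are incompressible in $M$ \cite[Lemma 4.1]{M3}. Active regions are atoroidal. The canonical system in step 2 is non-empty by \cite[Theorem 2.1]{M3}. Write $\Omega_X$ for the part of $X$ outside the new regions.

The \emph{sheets} are the components of $\partial M$, of the closed surfaces, and of the surfaces $S_X$. Their union $Z$ is a 2-complex whose singular set consists of the circles $\partial S_X$. These circles divide the sheets into \emph{faces}. The components of $M$ cut along $Z$, called \emph{pieces}, are compression bodies, $I$-bundles over closed surfaces and Seifert fibred spaces.

Let $h(M)$ be the minimum, over short hierarchies, of the number of closed sheets plus the sum of $|\chi|$ over all sheets.

\begin{lem}\label{lem:genus}
If $M$ has a triangulation with $t$ tetrahedra, then $h(M)\le2^{O(t)}$.
\end{lem}

\begin{proof}
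A component of $\Omega_X$ that meets $S_X$ is not an $I$-bundle over a closed surface. Indeed $S_X$ is essential, its boundary lies on $\partial X$, and $X$ is active. By Kneser--Haken finiteness there are therefore $O(t)$ active regions. In particular the construction terminates.

If $M$ is closed and atoroidal, its first surface can be taken to be fundamental or the double of a fundamental surface~\cite{JO}. So it has $|\chi|\le2^{O(t)}$. Matveev's complexity does not increase under cutting along incompressible surfaces \cite[Corollary 4.2.14]{Ma}. An active region with no essential annuli thus has a special spine with $O(t)$ vertices \cite[Theorem 2.2.4]{Ma}, and hence a triangulation with $O(t)$ tetrahedra.

By Cramer's rule, some integral 1-cocycle with entries at most $2^{O(t)}$ is non-trivial on the boundary of this region. Compress a dual surface and take a suitable component. This gives $S_X$ with $|\chi(S_X)|\le2^{O(t)}$.

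The number of canonical annuli in a region is at most linear in the total genus of its boundary. Compression does not increase total genus. So each of the $O(t)$ steps multiplies the total genus of the closed sheets by at most a constant and adds at most $2^{O(t)}$.
\end{proof}

Theorem~\ref{thm:intro} follows from this lemma and our main result.

\begin{thm}\label{thm:main}
There is a constant $C$ with this property. Let $M$ be a Haken 3-manifold which is not a closed Seifert fibred space. Let $P$ and $Q$ be triangulations of $M$ with $p$ and $q$ tetrahedra. Then at most $(p+q+h(M))^C$ Pachner moves transform $P$ into a triangulation isomorphic to $Q$. The isomorphism preserves each component of $\partial M$ and is isotopic to a homeomorphism supported in the characteristic submanifold.
\end{thm}

\section{PROOF OF THE MAIN THEOREM}\label{sec:proof}

Put $n=p+q+h(M)$, and fix a short hierarchy attaining $h(M)$. Write $K_1,K_2$ for the two skeleta, initially $P$ and $Q$. By Lemma~\ref{lem:basic} it suffices to make them equivalent after a homeomorphism of the stated kind.

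If $M$ is Seifert fibred, this is Lemma~\ref{lem:seifert}. For $T^2\times I$ we first match one boundary torus by Lemma~\ref{lem:curves}(d). If $M$ is a torus bundle with Anosov monodromy, realise the fibre by (N2). Match the two structures on it by Lemmas~\ref{lem:transport} and~\ref{lem:pa}; a power of the monodromy is induced by an isotopy of $M$. Then apply Lemma~\ref{lem:seifert}. We exclude these cases from now on.

A curve in a sheet is called \emph{bounded} if it is bounded for both skeleta, and $\|x\|$ denotes the larger of its two norms.

\step{Step 1: the $I$-bundles of $M$.} Consider an $I$-bundle $E$ with $\chi(E)<0$ in the characteristic submanifold. In each skeleton we can realise its frontier by (N2), and then a system of vertical discs by (N5). If its base is closed, we first realise a vertical annulus by (N3). The vertical surfaces project to a small cell structure on the base, whose lift is close to the structure on the horizontal boundary.

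By Lemma~\ref{lem:curves}(d), a homeomorphism supported in $E$ makes the two structures on the base close. Apply it to $K_2$. The horizontal boundary of $E$ is now filled by bounded curves.

\step{Step 2: realising the hierarchy.} Realise the JSJ tori by (N2). In the atoroidal regions between them, realise the remaining closed sheets rel boundary by (N1). Parallel copies are obtained by inserting layers.

Give each $\Omega_X$ the pattern formed by the 1-skeleton of its inner boundary. If $X$ has no essential annuli, this pair is simple and (N1) applies to $S_X$. Otherwise the annuli $S_X$ are canonical for the pair and (N2) applies. Realise all the surfaces $S_X$ at once, recording the changes to $\partial X$ in layers just outside $X$.

This takes three rounds, however deeply the regions are nested. So, after an isotopy, both skeleta are small and contain $Z$.

\step{Step 3: estimates on the sheets.} Give each compression body piece the pattern of singular circles on its positive boundary. In auxiliary skeleta, realise its canonical annuli rel this pattern. The chambers are again compression bodies. Call a piece or chamber a \emph{window} if it is an $I$-bundle with $\chi<0$ and clean horizontal boundary. By Lemmas~\ref{lem:curves}, \ref{lem:transport} and~\ref{lem:rigid} we have:
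\begin{itemize}
\item[(i)] The singular circles and the boundary curves of the canonical annuli are bounded.
\item[(ii)] Where a simple chamber meets a sheet in a subsurface with $\chi<0$, that subsurface is filled by bounded curves or is a pair of pants.
\item[(iii)] If $x'$ is a surgery of $x$ in the horizontal boundary of a window, then $\|\beta(x')\|\le\|x\|+c$, with $c$ small and independent of $x$.
\end{itemize}

Suppose that an atoroidal JSJ piece is a bundle or semi-bundle, and that its first surface in the hierarchy is a fibre. Its monodromy $\varphi$ is pseudo-Anosov and is a composition of maps $\beta$ from at most three windows. By Lemmas~\ref{lem:transport} and~\ref{lem:pa}, the structures $\mu_1$ and $\varphi^k(\mu_2)$ on the fibre are close for some $k$.

For a bundle, $\varphi^k$ is induced by an isotopy of $M$ that returns $Z$ to itself. We apply this isotopy to $K_2$. For a semi-bundle, one of the involutions $\beta$ conjugates $\varphi$ to its inverse. So $\mu_1$ is also close to $\varphi^{-k}(\mu_2)$, and $\mu_2$ is close to $\varphi^{2k}(\mu_2)$. The lower bound on translation length~\cite{GT} then makes $|k|$ small. In both cases:
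\begin{itemize}
\item[(iv)] Such a fibre is filled by bounded curves.
\end{itemize}

\step{Step 4: the bounded curves spread.} Let $\cK_0$ consist of the curves from Step 1 and from (i), (ii) and (iv). Obtain $\cK_{j+1}$ from $\cK_j$ by adding all the curves $\beta(x')$ of (iii), for $x\in\cK_j$. The norms in $\cK_j$ exceed those in $\cK_0$ by at most $jc$.

In the sheets with $\chi<0$, take the complement of the subsurface filled by $\cK_j$ and discard its annuli and pairs of pants. Call the result $R_j$. These subsurfaces decrease, so $R_{j+1}=R_j$ for some small $j$. Write $R=R_j$.

\medskip\noindent\textbf{Claim.} $R$ is empty.
\medskip

Let $R'$ be a component of $R$. By (i) and (ii), on each side facing into $M$ it lies in the horizontal boundary of a window. If a curve of $\cK_j$ cut $\beta(R')$, then a curve of $\cK_{j+1}$ would cut $R'$. So $\beta(R')$ lies in a component of $R$, and by symmetry it is a component. The $I$-bundles over the components of $R$ therefore fit together. Each component $N$ of their union is a surface bundle, a semi-bundle, or an $I$-bundle with horizontal boundary in $\partial M$.

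In the last case $N$ is essential. Otherwise two disjoint incompressible subsurfaces of $\partial M$ with $\chi<0$ would be homotopic in $\partial M$, or one would be homotopic to a proper double cover. So $N$ is isotopic into the characteristic submanifold, contrary to Step 1.

In the other cases we first check that $\pi_1N$ injects into $\pi_1M$. The fibre group injects. If $\pi_1N$ did not, a component of the preimage of $N$ in the universal cover would be a bundle over a circle with fibre $\widetilde{R'}$. A loop running once around it would cross some lifted sheet in two distinct fibres. This is because lifts of closed sheets separate the universal cover, and lifts of $S_X$ separate the lift of $X$. But two distinct lifts of components of $R$ in one lifted sheet cannot have a common non-abelian stabiliser.

So the boundary tori of $N$ are incompressible, and $N$ is isotopic to a whole atoroidal JSJ piece. Its fibre group is normal and fixes a vertex of the tree dual to the first surface of the hierarchy in that piece. It therefore acts trivially on the tree, and that surface is a fibre. This contradicts (iv) and proves the claim.

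Apply Lemma~\ref{lem:curves}(e) in each face with $\chi<0$ to the surgeries of the curves of $\cK_j$. After inserting layers and performing an isotopy, the two skeleta agree on a subsurface $\Phi$ in the interior of the faces. Each component of $\Phi$ has $\chi<0$. The rest of $Z$ consists of annuli and tori, joined along the singular circles.

\step{Step 5: the remaining twisting.} Give each piece that meets $\Phi$ a new pattern, the 1-skeleton of its intersection with $\Phi$. The clean part of its boundary consists of cells of $\Phi$, annuli and tori. Realise the canonical annuli for this pattern in both skeleta, rel $\Phi$. Every chamber is now either Seifert fibred or simple with $\chi<0$. Insert layers so that the simple chambers meet $Z$ only along $\Phi$.

By Lemma~\ref{lem:rigid}, the two structures on the boundary of a simple chamber are close. They already agree outside some pairwise non-isotopic annuli and some tori. So their relative twisting in each of these annuli is small, and we can make them equal by inserting layers. Lemma~\ref{lem:body} then makes the two skeleta agree inside all the simple chambers.

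Let $W$ be the rest of $M$. Cut it along the torus sheets. Each component is a union of Seifert fibred spaces glued along incompressible vertical annuli, so it is Seifert fibred. Its frontier annuli and its annuli in $\partial M$ are vertical. Reglue along a torus whenever the fibrations can be chosen to match. No closed component arises, because we have excluded closed Seifert fibred spaces and Anosov bundles.

If a resulting component is a solid torus or $T^2\times I$, its fibre is the core of one of these annuli, or can be chosen to be a short curve on its frontier. So Lemma~\ref{lem:seifert} applies to every component. On each torus that was not reglued, part (a) gives two distinct bounded fibres. By Lemma~\ref{lem:curves}(e) we can make the skeleta agree there. Finally apply part (b) to each component, taking $\partial_0W$ to be the part of its boundary not in $\partial M$. This makes the two skeleta equal.

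Apart from isotopies, we have applied homeomorphisms of three kinds: those of Step 1, twists along tori, and the fibre-preserving homeomorphisms of Lemma~\ref{lem:seifert}. Each preserves the components of $\partial M$. Each is isotopic to a homeomorphism supported in the characteristic submanifold, since essential tori, annuli and Seifert pairs can be isotoped into it, and twists along inessential tori and annuli are isotopic to the identity. This proves Theorem~\ref{thm:main}. \hfill$\Box$

\end{document}
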